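\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand\G{\mathcal G}
\newcommand\Z{\mathbf Z}
\newcommand\cs{\subset_c}
\newcommand\ce{=_c}
\newcommand\vin{\preccurlyeq}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\PD{PD}
\DeclareMathOperator\Stab{Stab}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Aut{Aut}

\begin{document}
\title{Quasi-actions on Bass--Serre trees of infinite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mosher, Sageev and Whyte proved quasi-isometric rigidity for finite graphs of groups whose depth zero vertex groups are coarse Poincar\'e duality groups satisfying a crossing graph condition. They assumed that the Bass--Serre tree has finite depth and that all vertex and edge groups have coarse finite type. We remove both assumptions. The edge groups need not even be finitely generated. All that we keep of finite depth is that each vertex group be virtually contained in one of depth zero, and without this the theorem is false. The main step is a splitting theorem, proved with minimal cuts, that places no restriction on the vertex or edge groups. It also gives Nielsen realization for every irreducible deformation space of trees.
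\end{abstract}

\section{Introduction}

When does a splitting of a finitely generated group pass to all groups quasi-isometric to it? Splittings over finite groups do, by Stallings' theorem \cite{Sta}. There are positive answers for the geometric decomposition of a Haken manifold, by Kapovich and Leeb \cite{KL}, for splittings over two-ended groups, by Papasoglu \cite{Pap05}, and for bushy graphs of coarse Poincar\'e duality groups of a single dimension, by Mosher, Sageev and Whyte \cite{MSW1}.

In \cite{MSW2} the last three authors allow vertex and edge groups of varying dimensions. They recover the whole graph of groups by an induction which starts at the largest edge groups and works down. This requires \emph{finite depth}: a bound on the length of chains of edge stabilizers, each virtually contained in the next with infinite index. Finite depth can fail for a single HNN extension over a free group, and it can be hard to decide whether it holds. In this paper we show that it is not needed. We begin with two consequences.

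\subsection{Example applications}

\begin{theorem}\label{Free}
Let $\G$ be a finite graph of groups whose vertex groups are coarse Poincar\'e duality groups of dimension at least $3$ and whose edge groups are free of finite rank. Every finitely generated group quasi-isometric to $\pi_1\G$ is the fundamental group of a finite graph of finitely generated groups, in which each edge group is virtually free and each vertex group is virtually free or quasi-isometric to a vertex group of $\G$.
\end{theorem}

This covers the HNN extension which is singled out in \cite[\S1.3]{MSW2} as beyond the methods of that paper.

A subgroup is \emph{elliptic} in a tree if it fixes a point.

\begin{theorem}[Nielsen realization]\label{Nielsen}
Let $G$ be a normal subgroup of finite index in a finitely generated group $\widehat G$, and let $G$ act on a tree $T$. Suppose that conjugation by $\widehat G$ preserves the class of subgroups of $G$ elliptic in $T$. Then $\widehat G$ acts on a tree in which the same subgroups of $G$ are elliptic.
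\end{theorem}

In the language of Guirardel and Levitt \cite{GL}, it follows that a finite subgroup of $\Out(G)$ which preserves an irreducible deformation space fixes a point of it. Earlier results treat locally finite trees \cite{Clay}, finite solvable groups acting on non-ascending spaces \cite[Corollary 8.4]{GL}, and free products \cite{HK}.

\subsection{The methods of proof: a special case}

Let $G=K*_\psi$, where $K$ is a closed hyperbolic $3$-manifold group and $\psi$ maps a free subgroup of $K$ onto an infinite index subgroup of itself. Let $H$ be quasi-isometric to $G$. Free groups cannot coarsely separate $K$, so quasi-isometries coarsely permute the cosets of $K$. Thus $H$ acts on the vertex set of the Bass--Serre tree, and on a connected graph $\Gamma$ with these vertices. It need not preserve the edges of the tree, and there is no largest edge group at which to start rebuilding them.

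We treat all edges at once. Given vertices $u,v$, we look among the cuts of $\Gamma$ that separate $u$ from $v$ and are invariant under $H_u\cap H_v$, and choose one of least weight modulo that group. With suitable weights any two such cuts are nested, even when their stabilizers are incommensurable. So they are the edges of an $H$-tree.

This tree can have vertex stabilizers that are too large. However, at each vertex any two incident edge groups are virtually contained in a third, or in a stabilizer of a vertex of $\Gamma$ lying there. This lets us split the vertex further, either along a locally finite tree or as an ascending HNN extension.

\subsection{The general setting}

For subgroups $A,B$ of a group, write $A\vin B$, and say that $A$ is \emph{virtually contained} in $B$, if $A\cap B$ has finite index in $A$. Let $\G$ be a finite graph of groups with fundamental group $G$ and Bass--Serre tree $T$. For vertices or edges $a,b$ of $T$, write $a\vin b$ if $G_a\vin G_b$. The \emph{vertex and edge spaces} $X_a\subset G$ are the left cosets of the vertex and edge groups. The following terms come from \cite{MSW2}.

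The graph $\G$ is \emph{irreducible} if an edge group can equal an incident vertex group only when the edge is a loop. A vertex $v$ of $T$ has \emph{depth zero} if $v\vin w$ implies $w\vin v$. A \emph{raft} is a commensurability class of depth zero vertices, together with the edges joining them. Vertices and edges outside the rafts have \emph{positive depth}. We call $\G$ \emph{admissible} if each vertex $t$ satisfies $t\vin v$ for some depth zero vertex $v$. Finite depth implies admissibility. So does the condition that all edge groups have infinite index in the incident vertex groups.

Let $v$ be a one vertex raft with $G_v$ coarse $\PD(n)$. An incident edge $e$ is a \emph{hyperplane} if $G_e$ is coarse $\PD(n-1)$. The \emph{crossing graph} has the hyperplanes at $v$ as vertices. Two are adjacent if their spaces cross each other in $X_v$, or are both crossed in $X_v$ by some incident edge space. The \emph{crossing graph condition} says that every incident edge whose space coarsely separates $X_v$ is a hyperplane, and that the crossing graph is connected or empty.

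\subsection{Statements of results}

Our hypotheses on $\G$ are these.
\begin{enumerate}
\item[(1)] $\G$ is finite, irreducible and admissible.
\item[(2)] No raft is a line.
\item[(3)] Depth zero vertex groups are coarse Poincar\'e duality groups.
\item[(4)] Each one vertex raft satisfies the crossing graph condition.
\end{enumerate}
By (1) and (3), $\pi_1\G$ is finitely generated.

\begin{theorem}[Quasi-isometric rigidity theorem]\label{Rigidity}
If $\G$ satisfies (1)--(4), then every finitely generated group quasi-isometric to $\pi_1\G$ is the fundamental group of a graph of groups $\G'$ satisfying (1)--(4). If $\pi_1\G$ is finitely presented, the vertex and edge groups of $\G'$ can be taken finitely generated.
\end{theorem}

Theorem 1.5 of \cite{MSW2} is the corresponding statement for the smaller class in which $\G$ also has finite type and finite depth, and all vertex and edge groups have coarse finite type. Admissibility cannot be omitted (Section~\ref{ExAdmissible}).

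A map $f$ \emph{matches} one family of sets with another if, for some constant, the image of each set of the first family is within that Hausdorff distance of a set of the second, and each set of the second arises in this way. A positive depth edge $e$ is \emph{essential} if each side of $e$ contains a depth zero vertex $v$ with $e\vin v$. A loop of $\G$ is \emph{steep} if one of its two injections is onto and the other has infinite index image.

\begin{theorem}[Quasi-isometric classification theorem]\label{Classes}
Let $\G,\G'$ satisfy (1)--(4). Every quasi-isometry $\pi_1\G\to\pi_1\G'$ matches the depth zero vertex spaces, and matches the essential edge spaces. If neither graph has a steep loop, it matches the families of all vertex and edge spaces. The constants depend only on $\G$, $\G'$ and the quasi-isometry constants.
\end{theorem}

A graph of finite depth has no steep loop, so this extends \cite[Theorem 1.6]{MSW2}. The last assertion can fail when there is a steep loop (Section~\ref{ExSteep}).

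The main work lies in the following theorem, which involves no Poincar\'e duality and no notion of depth.

\begin{theorem}[Splitting theorem]\label{Splitting}
Let $f\colon G\to H$ be a quasi-isometry of finitely generated groups. Let $G$ act on a tree $T$ with finite quotient, and let $P_1,\dots,P_m$ be subgroups of $H$. Suppose that, for some $C$,
\begin{itemize}
\item the image of each vertex space lies in the $C$-neighborhood of a left coset of some $P_i$, and
\item each left coset of each $P_i$ lies in the $C$-neighborhood of the image of a vertex space.
\end{itemize}
Then $H$ acts on a tree with finite quotient, so that each $P_i$ is elliptic and each vertex stabilizer is virtually contained in a conjugate of some $P_i$.
\end{theorem}

\paragraph{Relations with earlier work.} Papasoglu \cite{Pap07}, Vavrichek \cite{Vav} and Margolis \cite{Mar18} give other conditions under which the existence of a splitting is a quasi-isometry invariant. In particular, as noted in \cite{MSW2}, Papasoglu's results give \emph{some} splitting over a virtually free group for the HNN extension above, without control of the vertex groups. Margolis \cite{Mar21} obtains whole graphs of groups when the edge groups are commensurated coarse Poincar\'e duality groups.

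Our Section~\ref{SecVertex} adapts the vertex rigidity argument of \cite[\S3]{MSW2}, whose authors remark that coarse finite type can be weakened there. The main new argument is in Section~\ref{SecTree}. It draws on the uncrossing of minimum cuts by Gomory and Hu \cite{GH}, and on Dunwoody's structure trees and finiteness argument \cite{DD,Dun85,Dun17}. The use of long-range weights is in the spirit of Bergman \cite{Ber}, and Lemma~\ref{Exchange} is a discrete analogue of the covering arguments for least area surfaces in \cite{FHS}. We do not weaken the crossing graph condition. In particular we say nothing about surface vertex groups with free edge groups of rank at least two.

\subsection{Structure of the paper}

Section~\ref{SecPrelim} fixes notation and lists the results of coarse topology that we quote. Section~\ref{SecVertex} proves that depth zero vertex spaces are matched, and Section~\ref{SecEdge} deals with edge spaces. Section~\ref{SecTree} proves the Splitting Theorem and deduces tree rigidity; it does not depend on Sections~\ref{SecVertex} and~\ref{SecEdge}. The main theorems are assembled in Section~\ref{SecMain}. Section~\ref{SecApp} contains the applications and two counterexamples.

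\section{Preliminaries}\label{SecPrelim}

\subsection{Coarse language}

We write $A\cs B$ if $A$ lies in a neighborhood $N_r(B)$, and $A\ce B$ if also $B\cs A$. A statement about a family holds \emph{uniformly} if the same constants serve for all members. A \emph{coarse equivalence} is a uniformly proper map with coarsely dense image. A subgroup coarsely equivalent to a finitely generated group is finitely generated and quasi-isometric to it. For subgroups $A,B$ of a finitely generated group, $A\cs B$ if and only if $A\vin B$ \cite[\S2.2]{MSW2}.

Paths and components in a group are taken in its Cayley graph. A component of $Y-N_r(W)$ is \emph{deep} if it is not coarsely contained in $W$. The set $W$ \emph{coarsely separates} $Y$ if there are two deep components for some $r$. A set $A$ \emph{crosses} $W$ in $Y$ if, for some $r$, two components each contain points of $A$ arbitrarily far from $W$.

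\subsection{Bass--Serre trees}

Let a finitely generated group $G$ act on a tree $T$, without inversions and with finite quotient. Write $X$ for $G$ with a word metric. Choose a representative $a$ of each orbit of vertices and of edges, and put $X_{ga}=gG_a$. Then $X_a\ce G_a$ for every $a$, and the vertex spaces cover $X$. For a subtree $S$, let $X_S$ be the union of its vertex spaces. The two sides of an edge $e$ give sets $X_e^+$ and $X_e^-$. When $e$ is incident to $v$, we regard $X_e$ as a subset of $X_v$ after moving it a bounded distance.

\begin{lemma}\label{Between}
For each $r$ there is an $r'$ with the following property. If $p\in N_r(X_a)\cap N_r(X_b)$, then $d_T(a,b)\le r'$, and $p\in N_{r'}(X_c)$ for each vertex or edge $c$ between $a$ and $b$.
\end{lemma}

\begin{proof}
Translate $p$ to the identity. Only finitely many vertex and edge spaces meet $N_r(1)$.
\end{proof}

In particular, every path from $X_e^+$ to $X_e^-$ passes uniformly close to $X_e$.

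\begin{lemma}\label{Helly}
Let $\mathcal E$ be a set of edges of $T$, and let $Y\subset X$. Suppose that for each $e\in\mathcal E$, one of $N_R(X_e^+)$ and $N_R(X_e^-)$ contains $Y$. Then $Y\subset N_{R'}(X_S)$ for some component $S$ of $T-\mathcal E$, where $R'$ depends only on $R$.
\end{lemma}

\begin{proof}
For $p\in Y$ let $T(p)$ be the finite subtree spanned by the vertices $t$ with $p\in N_R(X_t)$. No edge of $\mathcal E$ separates $T(p)$ from $T(q)$. So when the components of $T-\mathcal E$ are collapsed, the images of these subtrees meet pairwise. Being finite, they have a common vertex. Now apply Lemma~\ref{Between}.
\end{proof}

\begin{lemma}[Rafts]\label{Rafts}
Suppose that the quotient graph of groups satisfies (1).
\begin{enumerate}
\item[(a)] Each raft $\rho$ is a locally finite subtree with no vertex of valence one, on which $\Stab(\rho)$ acts cocompactly. Hence $X_\rho\ce\Stab(\rho)$, and $\rho$ is a point, a line, or \emph{bushy}, meaning that it has infinitely many ends.
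\item[(b)] No depth zero vertex space is coarsely contained in the space of a positive depth edge, or of another raft.
\item[(c)] An edge of positive depth with a depth zero endpoint is essential.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a\vin b$ then $a\vin c$ for each $c$ between them, since $G_a\cap G_b$ fixes $c$. This shows that rafts are subtrees and, with Lemma~\ref{Between}, gives (b). The edges of $\rho$ at $v$ are those whose stabilizers have finite index in $G_v$, so there are finitely many. If there were exactly one, its stabilizer would be $G_v$. It would then project to a loop, so a second edge in its orbit would meet $v$, a contradiction. An element of $G$ taking one vertex of $\rho$ to another preserves $\rho$. This proves (a).

For (c), let $e=[v,t]$ with $v$ of depth zero, and choose a depth zero vertex $w$ with $t\vin w$. If $w$ is on the side of $t$ we are done. Otherwise $t\vin e\vin v$. Then $t$ has positive depth, so $e$ does not project to a loop, and there is some $g\in G_t-G_e$. The vertex $gv$ is on the side of $t$, and $e\vin t=gt\vin gv$.
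\end{proof}

\subsection{Coarse $\PD(n)$ spaces and groups}

A coarse $\PD(n)$ space is a uniformly acyclic complex of bounded geometry with a Poincar\'e duality chain equivalence of bounded displacement. A coarse $\PD(n)$ group is a finitely generated group quasi-isometric to such a space which is uniformly contractible and $n$-dimensional. See \cite{KK} and \cite[\S2.6]{MSW2}. We identify such a group with a model space when this affects only constants. We quote three results.

\begin{description}
\item[Duality] \cite[\S7]{KK}. Let $W\subset Y$ and $W'\subset Y'$ be coarsely equivalent subsets of a coarse $\PD(n)$ space and a coarse $\PD(m)$ space. For each $k$ the inverse systems
\[
H_{n-k}(Y,Y-N_rW)\quad\text{and}\quad H_{m-k}(Y',Y'-N_rW')
\]
are pro-isomorphic, both being pro-isomorphic to $H^k_c(N_rW)$. The shifts in $r$ depend only on the constants of $Y$, $Y'$ and the equivalence.
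\item[Jordan separation] \cite[Corollary 7.8]{KK}. Let $Z$ be a uniformly properly embedded coarse $\PD(n-1)$ space in a coarse $\PD(n)$ space $Y$. For large $s$, the set $Y-N_sZ$ has exactly two deep components $Y_s^\pm$, and each decreases as $s$ grows. There is an $s'$ such that $Y-N_{s'}Z\subset Y_s^+\cup Y_s^-$ and $Z\subset N_{s'}(Y_s^\pm)$. The constants depend only on $s$ and on those of $Y$, $Z$ and the embedding.
\item[Bushy rafts] \cite[\S4]{MSW1}, extending \cite{FM}. Let $\rho$ be a bushy raft of coarse $\PD(n-1)$ groups. The spaces $X_L$, for lines $L\subset\rho$, are uniformly coarsely equivalent to coarse $\PD(n)$ spaces with uniform constants. (They are coarse fibrations over a line; see also \cite{KK} and \cite[\S3.2]{MSW2}.) A quasi-isometry between the stabilizers of two such rafts matches vertex spaces, with a constant depending only on the quasi-isometry constants.
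\end{description}

Call a sequence of subsets $W_i\subset Y_i$ \emph{separating} if, for some $r$, there are points $p_i,q_i$ in different components of $Y_i-N_rW_i$ whose distances from $W_i$ tend to infinity.

\begin{lemma}\label{Sep}
\begin{enumerate}
\item[(a)] If a coarse $\PD(n)$ space embeds uniformly properly in a coarse $\PD(m)$ space, then $m\ge n$. If $m=n$ the image is coarsely dense, with a constant depending only on the data.
\item[(b)] Let $W_i\subset Y_i$ and $W_i'\subset Y_i'$ be coarsely equivalent subsets of coarse $\PD(n)$ and coarse $\PD(m)$ spaces, with all constants independent of $i$. Suppose $(W_i)$ is separating. Then $m\ge n-1$. If $m=n-1$, then $W_i'$ is uniformly coarsely dense in $Y_i'$ for large $i$. If $m=n$, then $(W_i')$ is separating.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $H_j(Y,Y-N_rW)$ vanishes for $j<0$. For $j=0$ it is $\Z$ if $N_rW=Y$, and zero otherwise. For $j=1$ it is $\widetilde H_0(Y-N_rW)$ if the complement is nonempty, and zero otherwise. Apply Duality, with $k=n$ for (a) and $k=n-1$ for (b).
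\end{proof}

\begin{lemma}\label{Subgroup}
Let $J$ be an infinite index subgroup of a finitely generated group $Y$. If some sequence of subsets $W_i$ of a fixed neighborhood of $J$ is separating in $Y$, then $J$ coarsely separates $Y$.
\end{lemma}

\begin{proof}
Choose $s$ so that $N_rW_i\subset N_sJ$ for all $i$. The components of $Y-N_sJ$ fall into finitely many $J$-orbits, so those which are not deep lie in a single neighborhood of $J$. Suppose there is only one deep component. It is $J$-invariant, so every point of $Y$ is within bounded distance of it. For large $i$, both $p_i$ and $q_i$ are then joined to it by paths missing $N_rW_i$, a contradiction.
\end{proof}

\section{Depth Zero Vertex Rigidity}\label{SecVertex}

In this section $\G$ and $\G'$ satisfy (1)--(4), and primes mark the objects belonging to $\G'$.

\begin{theorem}[Depth Zero Vertex Rigidity]\label{Vertex}
Every quasi-isometry $X\to X'$ matches depth zero vertex spaces, with a constant depending only on $\G$, $\G'$ and the quasi-isometry constants.
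\end{theorem}

A raft $\rho$ has \emph{dimension} $n$ if it is a single coarse $\PD(n)$ vertex $v$, or is bushy with coarse $\PD(n-1)$ vertex groups. Its \emph{sheets} are $X_v$ in the first case and the spaces $X_L$ in the second. Sheets are uniformly coarse $\PD(n)$, and any two points of $X_\rho$ lie in a common sheet. A one vertex raft is \emph{walled} if it has a hyperplane.

\subsection{Cutting a raft}

A sequence $Z_i\subset X$ \emph{cuts} a set $Y\subset X$ if, for some $r$, there are points $p_i,q_i\in Y$ in different components of $X-N_rZ_i$ whose distances from $Z_i$ tend to infinity. If $Y_i$ is a sheet containing $p_i$ and $q_i$, then for a large fixed $s$ the \emph{traces} $Y_i\cap N_sZ_i$ form a separating sequence.

The next two lemmas are versions of the non-crossing statements in \cite[\S3.2]{MSW2}.

\begin{lemma}\label{Outside}
Let $e_i$ be edges with exactly one endpoint in a raft $\rho$, and let $X^+_{e_i}$ be the side away from $\rho$. If the sets $Z_i$ lie in a uniform neighborhood of $X^+_{e_i}$, then they do not cut $X_\rho$.
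\end{lemma}

\begin{lemma}\label{Inside}
Let $v$ be a walled raft of dimension $n$. If the sets $Z_i\subset X_v$ are uniformly coarsely equivalent to coarse $\PD(n-1)$ spaces with uniform constants, then they do not cut $X_v$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Outside} when no $e_i$ is a hyperplane]
Passing to a subsequence and translating, we may assume $e_i=e$. Let $v$ be its endpoint in $\rho$. We claim:
\begin{enumerate}
\item[$(*)$] for each $s$ there is an $s'$ such that $X_\rho-N_{s'}X_e$ lies in a single component of $X-N_sX_e$.
\end{enumerate}
If $\rho=\{v\}$, then $X_e$ does not coarsely separate $X_v$, by (4), and $(*)$ follows from Lemma~\ref{Subgroup}.

Suppose $\rho$ is bushy. By Lemma~\ref{Between}, vertex spaces of $\rho$ far from $v$ are far from $X_e$. Each is coarsely connected, and adjacent ones are at bounded Hausdorff distance. So for a large ball $B\subset\rho$ about $v$ and a component $S$ of $\rho-B$, the set $X_S$ lies in one component of $X-N_sX_e$. Every point of $X_B$ is within a bounded distance of every such $X_S$. Hence each point of $X_B$ that is far enough from $X_e$ is joined to all the sets $X_S$ outside $N_sX_e$. Such points exist, since $G_e$ has infinite index in $G_v$. This proves $(*)$.

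Given $r$, Lemma~\ref{Between} lets us choose $s$ so that the component in $(*)$ misses $N_rZ_i$ for all $i$. The group $G_e$ acts coboundedly on $N_{s'}X_e$ and preserves $X_\rho$. So every point of $X_\rho$ is within bounded distance of that component. Points of $X_\rho$ far from $Z_i$ are therefore joined to it outside $N_rZ_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Inside}]
By Jordan separation, points of $X_v$ far enough from $Z_i$ lie in the deep components, uniformly in $i$. So it suffices to consider a single $Z$, and to rule out that for some $r$ and all large $s$ its deep components $Y_s^\pm\subset X_v$ lie in different components of $X-N_rZ$. Suppose that they do.

\emph{Step 1. For some $s$, no edge space at $v$ meets both $Y_s^+$ and $Y_s^-$.} Otherwise, after translating by elements $g_i\in G_v$ and passing to a subsequence, the sets $g_iZ$ cut a single incident edge space $X_e$. By Lemma~\ref{Rafts}(c) there is a depth zero vertex $w$ beyond $e$ with $e\vin w$. Take $w$ to be the vertex of its raft nearest to $v$, and let $e_1$ be the last edge of $[v,w]$. Then $X_e\cs X_{e_1}\cs X_w$, so the sets $g_iZ$ cut $X_w$. By the case of Lemma~\ref{Outside} already proved, $w$ is a one vertex raft and $e_1$ is a hyperplane at $w$. The traces of $g_iZ$ on $X_w$ are separating, and they lie uniformly near $X_{e_1}$. By Lemma~\ref{Sep}(b) they are eventually uniformly dense in $X_{e_1}$. Then $X_e$ lies in a uniform neighborhood of $g_iZ$, so it is not cut. This is a contradiction.

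Fix this $s$. Call an edge $e$ at $v$ \emph{positive} if $X_e$ misses $Y_s^-$, and \emph{negative} if $X_e$ misses $Y_s^+$. Every edge at $v$ has at least one sign.

\emph{Step 2. An edge $e_1$ whose space crosses that of a positive hyperplane $e$ is not negative.} Say $X_{e_1}$ goes deep into two components of $X_v-N_aX_e$. For large $b$, the connected set $Y_b^-$ misses $N_aX_e$, so it lies in a single component. In another component choose points $y_j\in X_{e_1}$ with $d(y_j,X_e)\to\infty$. Then $d(y_j,Y_b^-)\to\infty$. Since $Z\cs Y_b^-$, also $d(y_j,Z)\to\infty$. Thus $y_j\in Y_b^+\subset Y_s^+$ for large $j$. The same holds with the signs reversed.

\emph{Step 3.} The union of the hyperplane spaces is coarsely dense in $X_v$, so the hyperplanes are neither all positive nor all negative. As the crossing graph is connected, some positive hyperplane $e$ is adjacent to a hyperplane $e'$ that is not positive, and hence is negative. By Step 2, $X_{e'}$ does not cross $X_e$. So some edge space crosses both. By Step 2 that edge has neither sign, a contradiction.
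\end{proof}

\begin{proof}[End of the proof of Lemma~\ref{Outside}]
If $e$ is a hyperplane, then $(*)$ is Lemma~\ref{Inside} for the constant sequence $X_e$. The rest of the proof is unchanged.
\end{proof}

\begin{lemma}\label{InBushy}
Let $\rho$ be a bushy raft of dimension $n$, and let $Y\cs X_\rho$ be a uniformly properly embedded coarse $\PD(m)$ space, with $m\ge n$. Then $m=n$, and $Y$ is cut by a sequence of subsets of $Y$ that are uniformly coarse $\PD(n-1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Sep}(a), $Y$ is not coarsely contained in a vertex space of $\rho$. By Lemma~\ref{Helly}, applied to the edges of $\rho$, and Lemma~\ref{Between}, there are edges $e_j$ of $\rho$ such that the sets $X_{e_j}$ cut $Y$. These spaces are uniformly coarse $\PD(n-1)$. Lemma~\ref{Sep}(b) shows that $m=n$ and that their traces on $Y$ are eventually uniformly dense in them. The traces are the required sequence.
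\end{proof}

\subsection{Proof of the Depth Zero Vertex Rigidity Theorem}

We first show that every quasi-isometry $X\to X'$ or $X'\to X$ carries each raft space into a neighborhood of a raft space, of radius depending only on the quasi-isometry constants. Rank the rafts of $T$ and $T'$ by dimension, placing walled rafts above the others of the same dimension. We use downward induction on rank.

Suppose the assertion fails for a raft $\rho$ of dimension $n$, say in $T$, and holds for all rafts of higher rank. Apply Lemma~\ref{Helly} to the positive depth edges of $T'$. By admissibility, each positive depth vertex space is uniformly near a subset of a raft space. So after translating and passing to a subsequence, we obtain uniform quasi-isometries $f_i\colon X\to X'$ and a positive depth edge $e$ of $T'$ such that $f_i(X_\rho)$ is not contained in the $i$-neighborhood of either side of $e$. Let $\bar f_i$ be uniform coarse inverses. Then the sets $Z_i=\bar f_i(X'_e)$ cut $X_\rho$. Let $W_i$ be their separating traces on sheets of $\rho$.

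Choose a depth zero vertex $w$ of $T'$ with $e\vin w$, nearest to $e$ in its raft $\rho'$. Let $e_1$ be the last edge on the path from $e$ to $w$, possibly $e$ itself. The sets $f_i(W_i)$ lie uniformly near $X'_{e_1}$, which is not coarsely dense in $X'_w$. So $X'_w$ is coarse $\PD(m)$ with $m\ge n$, by Lemma~\ref{Sep}(b).

\paragraph{The raft $\rho'$ outranks $\rho$.} This is clear unless $\rho'=\{w\}$ and $m=n$. In that case the sets $f_i(W_i)$ are separating in $X'_w$. By Lemma~\ref{Subgroup} and (4), $e_1$ is a hyperplane, so $\rho'$ is walled. By Lemma~\ref{Sep}(b), $f_i(W_i)$ is eventually uniformly dense in $X'_{e_1}$. Thus the sets $W_i$ are uniformly coarse $\PD(n-1)$ and uniformly Hausdorff close to $Z_i$, so they cut $X_\rho$. By Lemma~\ref{Inside}, $\rho$ is not walled.

\paragraph{The contradiction.} By induction, $\bar f_i(X'_{\rho'})$ lies in a uniform neighborhood of a raft space $X_{\rho_i}$, and hence so does $Z_i$. By Lemma~\ref{Outside}, $\rho_i=\rho$ for all large $i$. Let $Y'$ be a sheet of $\rho'$. It has dimension at least $n$, and $\bar f_i(Y')\cs X_\rho$.

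Suppose $\rho=\{v\}$. By Lemma~\ref{Sep}(a), $Y'$ has dimension $n$, so $Y'=X'_w$, and $\bar f_i(Y')$ is uniformly dense in $X_v$. Then $f_i(X_v)$ lies uniformly near $X'_w$, which is on one side of $e$. This contradicts the choice of $f_i$.

Suppose $\rho$ is bushy, and fix a large $i$. By Lemma~\ref{InBushy}, $Y'$ again has dimension $n$. So $Y'=X'_w$ with $w$ walled, and $X'_w$ is cut in $X'$ by uniformly coarse $\PD(n-1)$ subsets of itself. This contradicts Lemma~\ref{Inside}, and completes the induction.

\medskip
Now apply the assertion to a quasi-isometry $f$ and to its coarse inverse. By Lemma~\ref{Rafts}(b), $f$ matches raft spaces. A one vertex raft of dimension $n$ cannot be matched with a bushy raft of dimension $n'$. Indeed, a sheet of the latter is not coarsely dense in it, so $n'<n$ by Lemma~\ref{Sep}(a), whereas $n\le n'$ by Lemma~\ref{InBushy}. Two matched bushy rafts have the same dimension, by Lemma~\ref{InBushy}. The map $f$ induces a quasi-isometry of their stabilizers with uniform constants, and this matches their vertex spaces by the result quoted above. \qed

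\section{Infinite depth graphs of groups}\label{SecEdge}

In this section $\G$ and $\G'$ satisfy (1) and have finitely generated fundamental groups.

\subsection{Essential edges}

\begin{proposition}\label{Steep}
A positive depth edge of $T$ which is not essential projects to a steep loop.
\end{proposition}

\begin{proof}
Let $e=[t,t']$, where no depth zero vertex $w$ on the side of $t$ satisfies $e\vin w$. Choose a depth zero vertex $w$ with $t\vin w$. It lies on the side of $t'$. If $g\in G_t-G_e$, then $gw$ lies on the side of $t$ and $t\vin gw$, which is impossible. So $G_t=G_e$, and by irreducibility $t'=\gamma t$ for some $\gamma\in G$. This element is hyperbolic, and its axis passes through $e$. If $G_t$ had finite index in $G_{t'}=\gamma G_t\gamma^{-1}$, then $e\vin\gamma^{-j}w$ for all $j$. But $\gamma^{-j}w$ lies on the side of $t$ for large $j$.
\end{proof}

\subsection{Vertex--Edge Rigidity}

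\begin{proposition}\label{Edge}
A quasi-isometry $f\colon X\to X'$ that matches depth zero vertex spaces also matches essential edge spaces. If neither graph has a steep loop, it matches the families of all vertex and edge spaces. The constants depend only on the graphs, the quasi-isometry constants and the given matching constant.
\end{proposition}

\begin{proof}
Let $e$ be essential. There are depth zero vertices $u,v$ on opposite sides of $e$ with $X_e\subset N_c(X_u)\cap N_c(X_v)$. We can take $c$ independent of $e$, since there are finitely many orbits of edges. Let $u',v'$ be matched with $u,v$, and let $[u',v']$ have vertices $t_0,\dots,t_k$ and edges $e_1,\dots,e_k$. By Lemma~\ref{Between}, $f(X_e)\cs X'_{e_j}$ for every $j$.

Suppose that all these inclusions are strict. Choose depth zero vertices $w_j'$ with $t_j\vin w_j'$, and matched vertices $w_j$ of $T$, with $w_0=u$ and $w_k=v$. The spaces of $w_{j-1}$ and $w_j$ both coarsely contain $\bar f(X'_{e_j})$, which is not coarsely contained in $X_e$. So $w_{j-1}$ and $w_j$ are on the same side of $e$. Hence so are $u$ and $v$, a contradiction.

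Thus $f(X_e)\ce X'_{e_j}$ for some $j$. The edge $e_j$ has positive depth, by Lemma~\ref{Rafts}(b), and it is essential. The spaces $X'_{u'}$ and $X'_{v'}$ come within a bounded distance of each other, so the triples $(u',e_j,v')$ lie in finitely many orbits. Therefore $X'_{e_j}$ lies uniformly near both spaces. Lemma~\ref{Between}, used in both trees, now bounds the Hausdorff distance between $f(X_e)$ and $X'_{e_j}$. The same argument applies to $\bar f$.

If there are no steep loops, all positive depth edges are essential. An edge in a raft is commensurable with its endpoints. A positive depth vertex $t$ is commensurable with the first edge on a path to a depth zero vertex $w$ with $t\vin w$. So all the remaining spaces are matched too.
\end{proof}

\begin{proposition}\label{Transfer}
Suppose that $f\colon X\to X'$ matches depth zero vertex spaces. If $\G$ satisfies (2), then so does $\G'$. If $\G$ satisfies (2)--(4), then so does $\G'$.
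\end{proposition}

\begin{proof}
Rafts correspond to the coarse equivalence classes of depth zero vertex spaces. Within a raft, distance in the tree and Hausdorff distance between vertex spaces bound each other, by Lemma~\ref{Between}. So corresponding rafts are quasi-isometric trees. This gives (2), and shows that one vertex rafts correspond. Condition (3) is immediate.

Let $v,v'$ be corresponding one vertex rafts, and identify $X_v$ with $X'_{v'}$ by $f$. An edge space at $v$ is coarsely contained in another depth zero vertex space, by Lemma~\ref{Rafts}(c). Hence it is coarsely contained in an edge space at $v'$, by Lemma~\ref{Between}. The same holds with $v$ and $v'$ exchanged.

Suppose an edge space at $v'$ coarsely separates, as each hyperplane space does. An edge space at $v$ which coarsely contains it also coarsely separates, by Lemma~\ref{Subgroup}, and so belongs to a hyperplane. The two spaces are coarsely equal, by Lemma~\ref{Sep}(b). This proves the first half of the crossing graph condition at $v'$. We can now argue in the other direction, so $v$ and $v'$ have the same hyperplane spaces up to $\ce$.

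If an edge space crosses two hyperplane spaces, then so does any edge space which coarsely contains it. So adjacency is the same at $v$ and at $v'$. A connected nonempty crossing graph has more than one vertex, so each of its hyperplanes is crossed by some edge space. Hence distinct hyperplanes with coarsely equal spaces are adjacent, both at $v$ and at $v'$. It follows that the crossing graph of $v'$ is connected or empty.
\end{proof}

\section{Tree Rigidity}\label{SecTree}

\subsection{Networks, and an outline of the proof}

\begin{definition}
A \emph{network} for a group $K$ is a connected graph $\Gamma=(V,E)$ on which $K$ acts, freely and with finitely many orbits on $E\neq\emptyset$, together with a $K$-invariant metric on $E$ whose balls are finite. Loops and multiple edges are allowed.
\end{definition}

The group $K$ is countable, but it need not be finitely generated. Let $E(x)$ be the set of edges at a vertex $x$. For $A\subset V$, let $A^*=V-A$, and let $\delta A$ be the set of edges joining $A$ to $A^*$. Neighborhoods of sets of edges refer to the given metric on $E$.

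For $C\le K$, a set of edges is \emph{$C$-finite} if it lies in finitely many $C$-orbits, or equivalently in a neighborhood of one $C$-orbit. Since the action is free, a set which is $C$-finite and $D$-finite is $(C\cap D)$-finite, and a $D$-orbit is $C$-finite if and only if $D\vin C$. The set $E(x)$ is $K_x$-invariant and $K_x$-finite. So $K_x\vin K_y$, written $x\vin y$, is equivalent to $E(x)\cs E(y)$.

Pairs of edges at distance at most $r$ fall into finitely many orbits. Hence for each $r$ there is an $r'$ such that:
\begin{enumerate}
\item[(P)] if $\eps\in N_r(E(x))$, then each endpoint of $\eps$ is joined to $x$ by a path with edges in $N_{r'}(\eps)$. In particular, if a set $A$ separates $x$ from an endpoint of $\eps$, then $\eps\in N_{r'}(\delta A)$.
\end{enumerate}

\begin{definition}
A network is \emph{tree-like} if there are a tree $T$, maps $\tau\colon V\to V(T)$ and $\sigma\colon V(T)\to V$, and a constant $c$, such that for each vertex $t$ of $T$ the \emph{bag}
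\[
B_t=\{\text{edges }xy\text{ of }\Gamma : t\in[\tau x,\tau y]\}
\]
lies in $N_c(E(\sigma t))$. No action on $T$ is assumed.
\end{definition}

Note that $E(x)\subset B_{\tau x}$. A path of positive length from $x$ to $y$ contains an edge of $B_t$ for every $t\in[\tau x,\tau y]$.

\begin{theorem}\label{Network}
If a finitely generated group $H$ has a tree-like network $\Gamma$, then $H$ acts on a tree so that each $H_x$, $x\in V$, is elliptic, and each vertex stabilizer is virtually contained in some $H_x$.
\end{theorem}

We first apply this theorem.

\begin{proof}[Proof of the Splitting Theorem~\ref{Splitting}]
Let $V$ be the disjoint union of the coset spaces $H/P_i$, and let $S$ be a finite generating set of $H$. For each $h\in H$, join $hP_1$ by an edge to $hsP_1$ for each $s\in S$, and to $hP_i$ for each $i$. The edge set is the product of $H$ with a finite set, and we give it the product metric. This is a network, in which $E(hP_i)$ is uniformly close to the coset $hP_i$.

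Let $\tau x$ be a vertex $t$ such that the coset $x$ lies in $N_C(f(X_t))$. Let $\sigma t$ be a coset whose $C$-neighborhood contains $f(X_t)$. Consider an edge $xy$ indexed by $h$. The point $\bar f(h)$ is uniformly near $X_{\tau x}$ and $X_{\tau y}$, and so, by Lemma~\ref{Between}, uniformly near $X_t$ for each $t\in[\tau x,\tau y]$. Thus $h$ is uniformly near the coset $\sigma t$, and the network is tree-like.

Apply Theorem~\ref{Network}, subdivide any inverted edges, and pass to a minimal invariant subtree. This has finite quotient because $H$ is finitely generated.
\end{proof}

The proof of Theorem~\ref{Network} has four steps. We show that minimal cuts are nested, that they fall into finitely many orbits, that the resulting tree has a ``directed'' network at each vertex, and that the theorem holds for directed networks.

\subsection{Step 1: Minimal cuts are nested}

Let $\Gamma$ be a network for $H$. We enlarge it to a weighted graph in which any two vertices are adjacent. The edges of $\Gamma$ have weight $1$. Choose representatives $(x_j,y_j)$ of the countably many orbits of pairs of distinct vertices, and a path in $\Gamma$ from $x_j$ to $y_j$, of length $\ell_j$. Choose $\mu_j>0$ with $\sum\mu_j\ell_j\le 1/2$. For each $j$ and each $h\in H$, add a new edge of weight $\mu_j$ joining $hx_j$ to $hy_j$. The action on edges is still free. The notation $\delta A$ continues to refer to $\Gamma$.

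For $C\le H$ and disjoint $C$-invariant sets $P,Q\subset V$, let $\mu_C(P,Q)$ be the total weight of the $C$-orbits of old and new edges joining $P$ to $Q$. It is positive if $P$ and $Q$ are nonempty. If a new edge leaves a $C$-invariant set $A$, then the corresponding translate of the chosen path contains an edge of $\delta A$. That edge, together with $j$ and its position on the path, determines the new edge. Hence
\begin{equation}\label{Weights}
\text{the new edges contribute at most $\tfrac12|\delta A/C|$ to $\mu_C(A,A^*)$.}
\end{equation}
In particular $\mu_C(A,A^*)$ is finite exactly when $\delta A$ is $C$-finite.

\begin{definition}
Let $u\ne v$ be vertices and put $C=H_u\cap H_v$. The pair $(u,v)$ is \emph{separable} if some set containing $u$ and not $v$ has $C$-finite coboundary. A \emph{minimal cut} for a separable pair is a $C$-invariant set $A$, containing $u$ and not $v$, for which $\mu_C(A,A^*)$ is least.
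\end{definition}

Minimal cuts exist. Indeed, if $A_0$ shows that the pair is separable, then the component of $u$ in $\Gamma-C\cdot\delta A_0$ is a competitor of finite weight. The competitors form a closed subset of $\{0,1\}^V$, and the weight is lower semicontinuous on it.

If $A$ is a minimal cut for $(u,v)$, then $A^*$ is one for $(v,u)$. The set $\delta A$ is nonempty and $C$-finite. So $C$ has finite index in the stabilizer of $A$, and $\delta A$ is coarsely contained in both $E(u)$ and $E(v)$.

The key point is that $A$ also minimizes against competitors with less symmetry.

\begin{lemma}[Exchange]\label{Exchange}
Let $A$ be a minimal cut for $(u,v)$, and let $D$ be any subgroup of $C=H_u\cap H_v$. Let $Q\subset A-\{u\}$ be $D$-invariant, with $\delta Q$ $D$-finite. Then
\[
\mu_D(Q,A^*)\le\mu_D(Q,A-Q)<\infty.
\]
\end{lemma}

\begin{proof}
For a vertex $x$, let $n(x)$ be the number of cosets $gD\in C/D$ with $x\in gQ$. For an old or new edge $\eps$, let $m(\eps)$ be the number of cosets $gD\in C/D$ such that $gQ$ separates its endpoints. Both functions are $C$-invariant. Since $C$ acts freely on edges, summing weight times $m$ over the $C$-orbits of edges inside $A$ gives $\mu_D(Q,A-Q)$. The same sum over edges from $A$ to $A^*$ gives $\mu_D(Q,A^*)$. Both are finite by \eqref{Weights}, so $m$ is finite on every edge.

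We have $n(u)=0$. So $n(x)=m(\eps)$ for an edge $\eps$ joining $u$ to $x$, and $n$ is finite. On an edge $xy$ inside $A$ we have $m\ge|n(x)-n(y)|$. On an edge from $x\in A$ to $A^*$ we have $m=n(x)$.

For $k\ge1$ let $Q_k=\{x:n(x)\ge k\}$. This is a $C$-invariant subset of $A-\{u\}$. Comparing $A$ with the competitor $A-Q_k$ gives $\mu_C(Q_k,A-Q_k)\ge\mu_C(Q_k,A^*)$. Therefore
\[
\mu_D(Q,A-Q)\ge\sum_k\mu_C(Q_k,A-Q_k)\ge\sum_k\mu_C(Q_k,A^*)=\mu_D(Q,A^*).\qedhere
\]
\end{proof}

\begin{lemma}\label{Bond}
Both sides of a minimal cut span connected subgraphs of $\Gamma$.
\end{lemma}

\begin{proof}
Let $Q$ be the union of the components of $A$ not containing $u$, and suppose $Q\neq\emptyset$. Then $\delta Q\subset\delta A$, so only new edges join $Q$ to $A-Q$. By \eqref{Weights},
\[
\mu_C(Q,A-Q)\le\tfrac12|\delta Q/C|<\mu_C(Q,A^*).
\]
This contradicts Lemma~\ref{Exchange}. The same applies to $A^*$.
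\end{proof}

\begin{proposition}\label{Nested}
Any two minimal cuts $A,B$ are nested: one of the four corners $A\cap B$, $A\cap B^*$, $A^*\cap B$, $A^*\cap B^*$ is empty.
\end{proposition}

\begin{proof}
Let $A$ be minimal for $(u,v)$ and $B$ for $(x,y)$. Put $C=H_u\cap H_v$, $D=H_x\cap H_y$ and $L=C\cap D$. The corners are $L$-invariant, and we write $\mu$ for $\mu_L$. Suppose that all four are nonempty.

First, no corner $Q$ with $L$-finite coboundary can avoid all of $u,v,x,y$. To see this, let $P_A$ be the other corner on the same side of $A$, let $P_B$ be the other corner on the same side of $B$, and let $O$ be the opposite corner. Lemma~\ref{Exchange}, for the two cuts, gives
\[
\mu(Q,P_A)\ge\mu(Q,P_B)+\mu(Q,O),\qquad \mu(Q,P_B)\ge\mu(Q,P_A)+\mu(Q,O).
\]
All terms are finite and $\mu(Q,O)>0$, so this is impossible.

\emph{Case 1: one cut fails to separate the pair belonging to the other.} After renaming, $x,y\in A$ and $v\in A^*\cap B^*$. The corner $Q=A^*\cap B$ avoids $u,v,x,y$. An edge of $\delta Q$ either lies in $\delta A$ and has an endpoint in $B$, or lies in $\delta B$ and has an endpoint in $A^*$. Since $\delta A\cs E(v)$ and $v\notin B$, edges of the first kind are uniformly near $\delta B$, by (P). Since $\delta B\cs E(x)$ and $x\notin A^*$, edges of the second kind are uniformly near $\delta A$. So $\delta Q$ is both $C$-finite and $D$-finite, hence $L$-finite. This has been ruled out.

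\emph{Case 2: each cut separates both pairs.} By (P), $\delta A\cs\delta B$ and $\delta B\cs\delta A$. So every corner has $L$-finite coboundary, and therefore each corner contains exactly one of $u,v,x,y$. Call the corners $Q_u,Q_v,Q_x,Q_y$. After renaming, $A=Q_u\cup Q_x$ and $B=Q_u\cup Q_y$. Apply Lemma~\ref{Exchange} to $Q_x\subset A$, $Q_v\subset B^*$, $Q_y\subset A^*$ and $Q_u\subset B$ in turn, each time discarding the positive term from the opposite corner. This gives
\[
\mu(Q_u,Q_x)>\mu(Q_x,Q_v)>\mu(Q_v,Q_y)>\mu(Q_y,Q_u)>\mu(Q_u,Q_x),
\]
which is absurd.
\end{proof}

\subsection{Step 2: The structure tree}

From now on $H$ is finitely generated and $\Gamma$ is tree-like.

Let $\mathcal N$ be a union of finitely many orbits of minimal cuts, closed under complements. An edge $\eps$ lies in the coboundary of only finitely many members. This is because $H$ acts freely on edges and each $\delta A$ is $\Stab(A)$-finite. So only finitely many members separate two given vertices. By Proposition~\ref{Nested} and the standard construction \cite[\S II.1]{DD}, $\mathcal N$ is the set of oriented edges of an $H$-tree $\mathcal T$, possibly with inversions. There is an equivariant map $\nu\colon V\to V(\mathcal T)$ such that $x\in A$ if and only if the edge $A$ points toward $\nu x$.

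The next proof is a form of Dunwoody's finiteness argument \cite{Dun85}.

\begin{proposition}\label{Finite}
There are only finitely many orbits of minimal cuts.
\end{proposition}

\begin{proof}
We bound the number of orbits of edges of $\mathcal T$, independently of $\mathcal N$. Call $(x,y,z)\in V^3$ a \emph{triangle} if some edge is within $c$ of each of $E(x)$, $E(y)$, $E(z)$. Repetitions are allowed. There are finitely many orbits of triangles. We claim that every vertex $w$ of $\mathcal T$ is the median of $\nu x,\nu y,\nu z$ for some triangle.

Suppose not. Then $w\notin\nu(V)$, so $\mathcal T$ is not a point. Take an edge $A$ of $\mathcal T$ at $w$, and an edge $x_0y_0\in\delta A$. The segment $[\nu x_0,\nu y_0]$ contains a second edge $A'$ at $w$. For $x,y\in V$, define $\phi(x,y)\in\Z/2$ to be $1$ exactly when $[\nu x,\nu y]$ contains both $A$ and $A'$. For any triangle, two of the three images lie in the same component of $\mathcal T-w$. Hence
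\[
\phi(x,y)+\phi(y,z)+\phi(z,x)=0.
\]

Let $xy$ be an edge of $\Gamma$, and let $t_0,\dots,t_k$ be the vertices of $[\tau x,\tau y]$. Any three of $x,\sigma t_0,\dots,\sigma t_k,y$ form a triangle, so
\[
\phi(x,y)=\phi(x,\sigma\tau x)+\sum_{i=1}^k\phi(\sigma t_{i-1},\sigma t_i)+\phi(\sigma\tau y,y).
\]
Sum this over a cycle of $\Gamma$. Since $T$ is a tree, every term occurs an even number of times, and the sum is zero. So the edges of $\Gamma$ on which $\phi=1$ form a coboundary $\delta U$. It is nonempty, and it lies in $\delta A\cap\delta A'$. By Lemma~\ref{Bond}, $U$ is constant on each side of $A$ and on each side of $A'$. Thus $A$ and $A'$ give the same partition of $V$, although they are distinct edges of $\mathcal T$. This proves the claim.

So the number of orbits of vertices of $\mathcal T$ is bounded. Choose a maximal subtree of the quotient. For each orbit of unoriented edges outside it, count modulo $2$ the edges of that orbit in $[w,hw]$. This gives linearly independent homomorphisms $H\to\Z/2$, so the number of such orbits is at most the rank of $H$.
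\end{proof}

We now let $\mathcal T$ be the tree of \emph{all} minimal cuts. It is a point if there are none.

\subsection{Step 3: The vertices of the structure tree}

A network is \emph{directed} if for any two vertices $a,b$ there is a vertex $b'$ with $a\vin b'$ and $b\vin b'$.

\begin{lemma}\label{Valley}
A tree-like network which is not directed has a separable pair $(x,y)$ with $x\not\vin y$ and $y\not\vin x$.
\end{lemma}

\begin{proof}
Let $a,b$ have no upper bound, and let $t_0,\dots,t_k$ be the vertices of $[\tau a,\tau b]$. Put $B_i=B_{t_i}$. Let $A_i\subset V$ be the preimage under $\tau$ of the side of the edge $[t_{i-1},t_i]$ containing $t_{i-1}$, and put $S_i=\delta A_i$. Then
\[
B_0\supset S_1\subset B_1\supset S_2\subset\dots\supset S_k\subset B_k.
\]
Suppose that no coarsely strict descent in this sequence precedes a coarsely strict ascent. Then some $B_i$ coarsely contains both $B_0\supset E(a)$ and $B_k\supset E(b)$, and $\sigma t_i$ is an upper bound for $a$ and $b$. This is excluded. So there are $i\le j$ such that $S_i\ce S_j$, while $B_{i-1}\not\cs S_i$ and $B_j\not\cs S_j$.

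Put $x=\sigma t_{i-1}$ and $y=\sigma t_j$. Every edge of $B_{i-1}$ has an endpoint in $A_i$ and is within $c$ of $E(x)$. If $x\notin A_i$, then (P) gives $B_{i-1}\cs S_i$. So $x\in A_i$. Likewise $y\notin A_j$, and hence $y\notin A_i$. The set $S_i\ce S_j$ is coarsely contained in both $E(x)$ and $E(y)$, so $(x,y)$ is separable. If $x\vin y$, then $E(x)\cs S_i$ by (P), and so $B_{i-1}\cs S_i$, which is false. Likewise $y\not\vin x$.
\end{proof}

Fix a vertex $w$ of $\mathcal T$, and let $K=H_w$. We form a network $\Delta$ for $K$ by contracting each branch at $w$. Precisely, put $q(x)=x$ if $\nu x=w$, and otherwise let $q(x)$ be the edge of $\mathcal T$ at $w$ leading toward $\nu x$. The vertex set of $\Delta$ is $q(V)$. Its edges are the edges $xy$ of $\Gamma$ with $w\in[\nu x,\nu y]$, now joining $q(x)$ to $q(y)$, and they keep their metric. The graph $\Delta$ is connected. It has finitely many $K$-orbits of edges, because there are finitely many $H$-orbits of pairs consisting of an edge $xy$ and a vertex of $[\nu x,\nu y]$.

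Each vertex $a$ of $\Delta$ has a \emph{witness}: a vertex $\hat a\in q^{-1}(a)$ such that
\[
K_a\vin H_{\hat a}\quad\text{and}\quad E_\Delta(a)\cs E(\hat a).
\]
If $a\in V$, take $\hat a=a$. If $a$ is a minimal cut for $(u,v)$, take whichever of $u,v$ lies in $q^{-1}(a)$. By choosing witnesses for orbit representatives and translating, we make the second containment uniform.

\begin{proposition}\label{Directed}
The network $\Delta$ is tree-like and directed.
\end{proposition}

\begin{proof}
Use the same tree $T$, with the maps $a\mapsto\tau\hat a$ and $t\mapsto q(\sigma t)$. Let $\eps$ be an edge of $\Delta$ with endpoints $a,b$, and let $t\in[\tau\hat a,\tau\hat b]$. By (P), there is a path in $\Gamma$ from $\hat a$ to $\hat b$ which passes through $\eps$ and stays uniformly near it. This path contains an edge of $B_t$, so $\eps$ is uniformly near $E(\sigma t)$. Put $a'=q(\sigma t)$. Either $\eps$ is incident to $a'$ in $\Delta$, or by (P) it is uniformly near $\delta(q^{-1}a')\subset E_\Delta(a')$. So $\Delta$ is tree-like.

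Suppose that $\Delta$ is not directed, and let $(a,b)$ be the pair given by Lemma~\ref{Valley}. Take a set separating $a$ from $b$ in $\Delta$ with $(K_a\cap K_b)$-finite coboundary. Its preimage under $q$ separates $\hat a$ from $\hat b$, and has the same coboundary. Since $K_a\cap K_b\vin H_{\hat a}\cap H_{\hat b}$, the pair $(\hat a,\hat b)$ is separable in $\Gamma$.

A minimal cut $A$ for this pair is an edge of the segment $[\nu\hat a,\nu\hat b]$, which passes through $w$. Say $A$ lies between $w$ and $\nu\hat a$. Then $K_a\cap H_{\hat a}$ fixes $A$, and so
\[
K_a\vin\Stab(A)\vin H_{\hat a}\cap H_{\hat b}.
\]
The last group fixes $w$, and hence fixes $b=q(\hat b)$. Thus $a\vin b$, a contradiction.
\end{proof}

\subsection{Step 4: Directed networks}

\begin{proposition}\label{DirectedCase}
Let $\Delta$ be a directed tree-like network for a group $K$. Then $K$ acts on a tree so that each $K_a$ is elliptic and each vertex stabilizer is virtually contained in some $K_a$.
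\end{proposition}

In this subsection $d$ is the path metric on $\Delta$, and balls in $\Delta$ refer to $d$.

\begin{lemma}\label{Balls}
For each vertex $a$ and each $r$ there is a vertex $b$ with the following properties.
\begin{enumerate}
\item[(a)] Every vertex $a'$ with $d(a,a')\le r$ satisfies $a'\vin b$.
\item[(b)] The set $\{k\in K: d(a,ka)\le r\}$ is covered by $M$ left cosets of $K_b$, where $M$ depends only on $r$.
\end{enumerate}
In particular, a subgroup with bounded orbits is virtually contained in some $K_b$.
\end{lemma}

\begin{proof}
Let $E_r(a)$ be the set of edges with an endpoint within $r$ of $a$. We show by induction on $r$ that it is $K_b$-finite for some $b$. This is clear for $r=0$. The ball of radius $1$ about $a$ contains finitely many $K_a$-orbits of vertices, with representatives $a_j$, and $E_{r+1}(a)=K_a\cdot\bigcup_j E_r(a_j)$. By induction and directedness, the finite union is $K_{b_0}$-finite for some $b_0$ with $a\vin b_0$. The orbit $K_ab_0$ is then finite, and we may take $b$ to be an upper bound for it.

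Part (a) follows at once. The set in (b) carries an edge at $a$ into $E_r(a)$, so it is covered by finitely many right cosets of $K_b$. It is symmetric, so the same number of left cosets cover it. This number can be chosen independently of $a$, since there are finitely many orbits of vertices.
\end{proof}

\begin{lemma}\label{Quasitree}
There is a constant $c_1$ with the following property. If $m$ is a vertex on a geodesic from $b$ to $b'$, then there is a vertex $m'$ within $c_1$ of $m$ such that
\begin{enumerate}
\item[(a)] every path from $b$ to $b'$ passes within $c_1$ of $m'$, and
\item[(b)] if $a\vin b$ and $a\vin b'$, then $a\vin m'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $m$ is $b$ or $b'$, take $m'=m$. Otherwise let $t$ be the median of $\tau b,\tau m,\tau b'$, and put $m'=\sigma t$. By (P), the endpoints of all edges of $B_t$ are within bounded distance of $m'$. The geodesic contains such an edge on each side of $m$, so $d(m,m')$ is bounded. Every path from $b$ to $b'$ contains an edge of $B_t$, which gives (a). By (P) again, a set of edges coarsely contained in $E(b)$ and $E(b')$ is coarsely contained in $B_t\cs E(m')$. This gives (b).
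\end{proof}

By (a) and Manning's bottleneck criterion \cite{Man}, $\Delta$ is quasi-isometric to a tree.

\begin{proof}[Proof of Proposition~\ref{DirectedCase}]
By Lemma~\ref{Balls}, it suffices to find a $K$-tree in which each $K_a$ is elliptic and each vertex stabilizer has bounded orbits in $\Delta$.

\emph{Case 1: there is a vertex $o$ with $a\vin o$ for all $a$.} By Lemma~\ref{Balls}(b), the orbit $Ko$ meets each ball in a finite set. Joining its points at distance at most $r$, for large $r$, gives a connected, locally finite, vertex-transitive graph $\Lambda$, equivariantly quasi-isometric to $\Delta$. Let $\overline K$ be the closure of the image of $K$ in $\Aut(\Lambda)$. By a theorem of Kr\"on and M\"oller \cite{KM}, a compactly generated totally disconnected locally compact group whose rough Cayley graph is quasi-isometric to a tree is the fundamental group of a finite graph of compact open subgroups. This applies to $\overline K$. In the resulting tree, the elliptic subgroups of $K$ are exactly those with bounded orbits in $\Lambda$.

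\emph{Case 2: there is no such vertex.} We construct a homomorphism $\chi\colon K\to\Z$, and use it as a height function.

\emph{A fixed end.} Put $U(a)=\{b:a\vin b\}$. These sets are nonempty and are permuted by $K$. By directedness, any two contain a third. A ball has an upper bound $b$, by Lemma~\ref{Balls}(a), and if $a\not\vin b$ then $U(a)$ misses the ball. By Lemma~\ref{Quasitree}(b), geodesics between points of $U(a)$ stay within $c_1$ of $U(a)$. So these sets converge to a point $\xi$ of the Gromov boundary of $\Delta$, and $K$ fixes $\xi$.

By Kerr's theorem \cite{Kerr}, $\Delta$ admits a quasi-isometry to a tree with multiplicative constant $1$. Pull back a Busemann function of that tree, increasing toward $\xi$, to a function $h$ on the vertices of $\Delta$. Choose vertices $o_n$ mapping uniformly close to the successive vertices of a ray to $\xi$. Fix a vertex $o$, and put $\beta(k)=h(ko)-h(o)$. Each $k$ acts on the tree as an isometry up to a uniform additive error, and fixes $\xi$. So there is a constant $c_2$ such that:
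\begin{enumerate}
\item[(i)] $|h(ka)-h(a)-\beta(k)|\le c_2$ for all $k$ and $a$;
\item[(ii)] for each $k$, we have $d(o_n,ko_n)\le|\beta(k)|+c_2$ for all large $n$;
\item[(iii)] each path from $a$ to $a'$ has a vertex where $h\ge\frac12(h(a)+h(a')+d(a,a'))-c_2$.
\end{enumerate}
By (i), $|\beta(kk')-\beta(k)-\beta(k')|\le c_2$, and $|\beta|\le c_2$ on every $K_a$. Since $K$ acts coboundedly, $\beta$ is unbounded above and below.

\emph{The sets $\{|\beta|\le s\}$ are small.} Choose $g$ with $\beta(g)\ge c_2+1$, and put $s_0=\beta(g)+c_2$. Left multiplication by $g$ increases $\beta$ by an amount between $1$ and $s_0$. So each set $\{|\beta|\le s\}$ is covered by finitely many left translates of $\{|\beta|\le s_0\}$.

Apply Lemma~\ref{Balls} to $o_n$ with $r=s_0+c_2$, obtaining vertices $b_n$ and a number $M$. Fix a nonprincipal ultrafilter on the integers $n$, and let
\[
N=\{k\in K: k\in K_{b_n}\text{ for almost all }n\}.
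\]
This is a subgroup, and $|\beta|\le c_2$ on it. Take any $M+1$ elements of $\{|\beta|\le s_0\}$. By (ii), for each large $n$ two of them lie in the same left coset of $K_{b_n}$. One pair does so for almost all $n$, and that pair lies in one left coset of $N$. Therefore every set $\{|\beta|\le s\}$ is covered by finitely many left cosets of $N$.

\emph{The homomorphism.} Define $\bar\beta$ on $K/N$ by evaluating $\beta$ on chosen coset representatives. It differs from $\beta$ by at most $2c_2$, and bounded sets have finite preimages under it. So any two of the sets $Y_s=\{\bar\beta>s\}$ have finite symmetric difference, and
\[
Y_{\beta(k)+5c_2}\subset kY_0\subset Y_{\beta(k)-5c_2}.
\]
Write $[Y:Y']=|Y-Y'|-|Y'-Y|$. This index is additive and $K$-invariant, so $\chi(k)=[Y_0:kY_0]$ is a homomorphism $K\to\Z$. The function $s\mapsto[Y_0:Y_s]$ is nondecreasing and tends to $\pm\infty$ as $s\to\pm\infty$. Hence $\chi$ is bounded above on a subset of $K$ if and only if $\beta$ is, and likewise for bounds below. In particular $\chi$ vanishes on each $K_a$.

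\emph{The tree.} Choose orbit representatives $a_i$ for the vertices, and put $\eta(ka_i)=\chi(k)$. Let $\Delta_n$ be the subgraph spanned by the vertices with $\eta\le n$. By (i), $h$ is bounded above on each $\Delta_n$. Form a graph whose vertices are the pairs $(n,Y)$, with $n\in\Z$ and $Y$ a component of $\Delta_n$. Join $(n,Y)$ to $(n+1,Y')$ when $Y\subset Y'$. Each vertex has exactly one upward edge, and any two upward rays merge because $\Delta$ is connected. So this graph is a tree, and $K$ acts on it by $k(n,Y)=(n+\chi(k),kY)$.

The group $K_a$ fixes $(\eta(a),Y)$, where $Y$ is the component containing $a$. If $L$ is the stabilizer of any vertex $(n,Y)$, then $\chi(L)=0$, so $\beta$ is bounded on $L$. For $a\in Y$, the function $h$ is therefore bounded on the orbit $La$. Any two points of this orbit are joined by a path in $Y$, where $h$ is bounded above. By (iii) the orbit is bounded.
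\end{proof}

\begin{proof}[Proof of Theorem~\ref{Network}]
For a representative $w$ of each orbit of vertices of $\mathcal T$, Propositions~\ref{Directed} and~\ref{DirectedCase} give an $H_w$-tree $T_w$. The stabilizers in $H_w$ of the edges at $w$ are elliptic in $T_w$, and so are the groups $H_x$ with $\nu x=w$. Subdivide the inverted edges of $\mathcal T$. Then replace each original vertex $w$ by $T_w$, equivariantly, attaching each incident edge at a point fixed by its stabilizer.

Every $H_x$ is elliptic in the new tree. A vertex stabilizer of $T_w$ is virtually contained in some $K_a$, and hence in $H_{\hat a}$. The stabilizer of the midpoint of a minimal cut for $(u,v)$ is virtually contained in $H_u$.
\end{proof}

\subsection{The Tree Rigidity Theorem}

A quasi-isometry $H\to X$ turns left multiplication in $H$ into a quasi-action of $H$ on $X$.

\begin{theorem}[Tree Rigidity]\label{Tree}
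Let $\G$ satisfy (1) and (2), with $\pi_1\G$ finitely generated. Let $\varphi\colon H\to X$ be a quasi-isometry from a finitely generated group. Suppose that the elements of $H$ match the family of depth zero vertex spaces with itself, uniformly. Then $H=\pi_1\G'$, where $\G'$ satisfies (1) and (2) and $\varphi$ matches depth zero vertex spaces.

If $H$ is finitely presented and the depth zero vertex groups of $\G$ are finitely generated, then all vertex and edge groups of $\G'$ can be taken finitely generated.
\end{theorem}

\begin{proof}
Use $\varphi$ to regard the vertex spaces as subsets of $H$. The first step follows \cite{MSW2}. Rafts correspond to the coarse equivalence classes of depth zero vertex spaces. So $H$ acts on the set of rafts, and $hX_\rho$ is uniformly Hausdorff close to $X_{h\rho}$. If $h\in X_\rho$, then $h^{-1}\rho$ is one of the finitely many rafts whose spaces pass near the identity. Hence there are finitely many orbits of rafts, and $H_\rho\ce X_\rho$.

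Choose a representative $\rho$ of each orbit. If $\rho$ is a point, put $P_\rho=H_\rho$. If $\rho$ is bushy, then $H_\rho$ quasi-acts coboundedly on the tree $\rho$, by way of its vertex spaces. By \cite[Theorem 1]{MSW1}, a cobounded quasi-action on a bushy tree of bounded valence is quasiconjugate to an action on such a tree. Let $P_\rho$ be a vertex stabilizer of that action. For a vertex $u\in\rho$ and large $r$, the set of elements of $H_\rho$ moving $u$ at most $r$ is coarsely equal both to $X_u$ and to $P_\rho$. So in either case the left cosets of the groups $P_\rho$ are matched with the depth zero vertex spaces.

By admissibility, each vertex space lies in a uniform neighborhood of one of depth zero. The Splitting Theorem therefore gives a cocompact $H$-tree $T'$, in which each $P_\rho$ is elliptic and each vertex stabilizer is virtually contained in a conjugate of some $P_\rho$. Collapse orbits of edges until the quotient $\G'$ is irreducible. This does not change the elliptic subgroups.

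Among the conjugates of the groups $P_\rho$, virtual containment implies commensurability. It follows that the depth zero vertices of $T'$ are exactly those whose stabilizers are commensurable with such a conjugate, and that $\G'$ is admissible. There are finitely many orbits of cosets and of vertices, so the cosets of the $P_\rho$ are matched with the depth zero vertex spaces of $\G'$. Condition (2) follows from Proposition~\ref{Transfer}.

For the last statement we modify $T'$ before collapsing, by the usual resolution argument \cite{Dun85}. Take the Cayley $2$-complex of a finite presentation of $H$ whose generators include generators of each $P_\rho$. Cone off the Cayley graph of each coset of each $P_\rho$. The resulting complex is simply connected and cocompact, and $H$ acts freely on its edges. It maps equivariantly to $T'$. The preimages of the midpoints of edges form a pattern of tracks, whose dual tree maps equivariantly to $T'$. In that tree each $P_\rho$ is still elliptic. Each edge stabilizer acts freely and cocompactly on a connected track, so it is finitely generated. Use this tree in place of $T'$. In a finite graph of groups with finitely generated fundamental group and edge groups, the vertex groups are finitely generated as well.
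\end{proof}

\section{Main Theorems}\label{SecMain}

\begin{proof}[Proof of the Rigidity Theorem~\ref{Rigidity}]
Let $H$ be quasi-isometric to $\pi_1\G$. Its quasi-action on $X$ is by uniform quasi-isometries, and these match depth zero vertex spaces uniformly, by Theorem~\ref{Vertex}. Theorem~\ref{Tree} gives $\G'$, and Proposition~\ref{Transfer} shows that it satisfies (3) and (4). The last statement follows from Theorem~\ref{Tree}, since finite presentability is a quasi-isometry invariant.
\end{proof}

\begin{proof}[Proof of the Classification Theorem~\ref{Classes}]
Combine Theorem~\ref{Vertex} with Proposition~\ref{Edge}.
\end{proof}

\section{Applications and Examples}\label{SecApp}

\subsection{Free edge groups}

\begin{proof}[Proof of Theorem~\ref{Free}]
The edge groups have infinite index in the vertex groups, so every vertex of $T$ is a one vertex raft. A tree has no compactly supported cohomology in degrees above $1$. So, by coarse Alexander duality, a free group of finite rank neither coarsely separates a coarse $\PD(n)$ group with $n\ge3$ nor is a hyperplane in it. Thus (1)--(4) hold, and $\pi_1\G$ is finitely presented.

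Take $\G'$ from Theorem~\ref{Rigidity}, with finitely generated vertex and edge groups. By Theorem~\ref{Classes}, its depth zero vertex groups are quasi-isometric to vertex groups of $\G$. Its rafts are points, as in the proof of Proposition~\ref{Transfer}. Its essential edge groups are quasi-isometric to free groups, so they are virtually free. Every other vertex or edge group is virtually contained in the stabilizer of an edge incident to a depth zero vertex. Such an edge is essential by Lemma~\ref{Rafts}(c). So these groups are virtually free too.
\end{proof}

\subsection{Deformation spaces}

\begin{proof}[Proof of Theorem~\ref{Nielsen}]
Pass to a minimal subtree of $T$, and let $P_1,\dots,P_m$ represent the vertex stabilizers. We apply the Splitting Theorem to the inclusion $G\to\widehat G$. Each vertex space is a coset of some $P_i$. Each coset of $P_i$ in $\widehat G$ has the form $gsP_i$, with $g\in G$ and $s$ in a fixed finite set. The set $sP_i$ is at finite Hausdorff distance from $sP_is^{-1}$, which is elliptic in $T$. So $gsP_i$ lies in a uniform neighborhood of a vertex space.

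We obtain a $\widehat G$-tree $T'$ in which each $P_i$ is elliptic. Hence all subgroups of $G$ elliptic in $T$ are elliptic in $T'$. Conversely, a subgroup of $G$ elliptic in $T'$ is virtually contained in a $\widehat G$-conjugate of some $P_i$. It then has a finite orbit in $T$, so it is elliptic there.
\end{proof}

Suppose a finite group $F\le\Out(G)$ preserves an irreducible deformation space. The center of $G$ acts trivially on the trees of that space. Apply the theorem to $G/Z(G)$ and the preimage of $F$ in $\Aut(G)$, as in \cite[\S8]{GL}. The minimal subtree of the resulting tree is a point of the space fixed by $F$.

\subsection{Admissibility is necessary}\label{ExAdmissible}

Let $F$ be free of rank two, and let $M_0$ be an ascending HNN extension of $F$ by an injection with infinite index image. Put
\[
M=M_0\times F,\qquad G=M\times M,\qquad H=G\rtimes\Z/2,
\]
where $\Z/2$ exchanges the factors. The group $G$ is an ascending HNN extension of $F\times F\times M$, again with infinite index image. This splitting is irreducible, and its vertex and edge groups have finite classifying spaces. It has no depth zero vertex, so (2)--(4) hold vacuously. Thus it meets all the hypotheses of \cite[Theorem 1.5]{MSW2} except finite depth.

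We claim that $H$ is not the fundamental group of any finite irreducible graph of groups satisfying (2) and (3). The action on the Bass--Serre tree of such a graph would be minimal. The two factors $M$ commute and are conjugate in $H$.

If they are elliptic, then $H$ fixes a point, so the tree is a point and $H$ is coarse $\PD$ by (3). This is false: by the K\"unneth formula, the top degree of $H^*(G;\Z G)$ is an infinite direct sum of copies of a nonzero group.

Otherwise each factor, being finitely generated, contains a hyperbolic element, and the other factor preserves its axis. The two axes coincide, and this line is $H$-invariant. So the tree is a line, and it is a single raft, contrary to (2).

\subsection{Steep loops are not rigid}\label{ExSteep}

Let $K$ be the fundamental group of a closed hyperbolic $3$-manifold, and let $F\le K$ be a malnormal free subgroup of rank two \cite{Kap}. Let $\psi\colon F\to F$ be an injection whose image is a proper malnormal subgroup. By M.~Hall's theorem there is a finitely generated group $A$ with $\psi(F)<A<F$, both inclusions having infinite index. Let $\G$ be the loop defining
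\[
G=\langle K,\gamma\mid\gamma^{-1}a\gamma=\psi(a),\ a\in F\rangle.
\]
Then $G=K*_FM$, where $M=\langle F,\gamma\rangle$ is an ascending HNN extension of $F$. Put $B=\gamma A\gamma^{-1}$. We have $\gamma^{-1}B\gamma<F<B<\gamma F\gamma^{-1}$, so $M$ is also an ascending HNN extension of $B$. This gives a second decomposition $\G'$ of $G$. It has vertex groups $K$ and $B$, an edge with group $F$ between them, and a steep loop at $B$. Both graphs satisfy (1)--(4), and all their groups have finite classifying spaces.

We claim that $A$, and hence $B$, is not commensurable with any stabilizer in the tree $T$ of $\G$. The vertex stabilizers are not virtually free, so consider the edges. At the vertex fixed by $K$, call an edge \emph{upper} or \emph{lower} according as it corresponds to a coset of $F$ or of $\psi(F)$, and extend this equivariantly. Each edge is upper at one end and lower at the other.

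The edges whose stabilizers virtually contain $\psi(F)$ form a subtree. By malnormality it has at most one upper and one lower edge at each vertex. When both occur, the lower group has infinite index in the upper one. So these stabilizers form a strictly increasing chain, in which $\psi(F)$ and $F$ are consecutive. None of them is commensurable with $A$.

Thus the identity map of $G$ does not match the vertex and edge spaces of $\G'$ with those of $\G$. The restriction on steep loops in Theorem~\ref{Classes} cannot be removed.

\end{document}
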